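\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Fill}{fill}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Measurable formal metrics]{Measurable formal metrics and the classification of conformally formal manifolds with $b_1=0$}
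\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed oriented $n$-manifolds with $b_1=0$ carry a bounded measurable Riemannian metric in which products of harmonic forms are harmonic. They are the formal manifolds whose real cohomology is isomorphic to a subalgebra of $\wedge^*\R^n$ closed under the Hodge star. The same condition characterizes Kangasniemi's conformally formal manifolds, and there is a parallel characterization of conformal formality in the Clifford sense. In dimension four the two conditions become $b_2^\pm\leq 3$ and $b_2^\pm\in\{0,1,3\}$. In particular, $(\S^2\times\S^2)\#(\S^2\times\S^2)$ is conformally formal.

These results follow from an existence theorem for bounded measurable coframes in which prescribed constant forms are closed and represent prescribed classes. It also gives a measurable hyperk\"ahler structure on every closed oriented $4$-manifold with $b_2^+\geq 3$. The method shows, moreover, that the Newlander--Nirenberg theorem fails for bounded measurable structures.
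\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric on a closed oriented $n$-manifold $M$ is \emph{formal} if the wedge product of any two harmonic forms is harmonic. Sullivan \cite{Su75} pointed out that the topology of $M$ can prevent the existence of such a metric, and Kotschick \cite{Ko} began the systematic search for the manifolds which have one. For smooth metrics the restrictions are severe. In dimension four, for instance, $M$ must have the real cohomology of a compact symmetric space.

The problem also makes sense for \emph{bounded measurable} metrics $g$, which satisfy $C^{-1}g_0\leq g\leq Cg_0$ almost everywhere for some smooth metric $g_0$. An $L^2$-form $\omega$ is then harmonic if $d\omega=0$ and $d\star_g\omega=0$ weakly, and each cohomology class still has exactly one harmonic representative; see \cite{Te}. Kangasniemi \cite{Ka} arrived at a conformally invariant version of this setting through quasiregular dynamics. He calls $M$ \emph{conformally formal} if, for some bounded measurable $g$, the $L^{n/k}$-solutions of
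\begin{equation}\label{eq:pharm}
 d\omega=0,\qquad d\bigl(\abs{\omega}_g^{\frac nk-2}\star_g\omega\bigr)=0
\end{equation}
in the degrees $0<k<n$ form an algebra together with the constants and a suitable space of $n$-forms which do not change sign.

It is proved in \cite{Ka} that a manifold with a uniformly quasiregular self-map of degree at least two is conformally formal, and that the cohomology of a conformally formal manifold embeds in $\wedge^*\R^n$ as a subalgebra closed under the Hodge star. This leaves open which manifolds are conformally formal, even for the main example $(\S^2\times\S^2)\#(\S^2\times\S^2)$ of that paper.

Our main theorem answers both this question and the measurable form of Sullivan's problem, in all dimensions, whenever the first Betti number vanishes. A \emph{manifold} is called formal if it is formal in the sense of rational homotopy theory \cite{Su77}.

\begin{thm}\label{thm:main}
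Let $M$ be a closed, connected, oriented, smooth $n$-manifold with $b_1(M)=0$. The following conditions are equivalent.
\begin{enumerate}
\item $M$ admits a formal bounded measurable Riemannian metric.
\item $M$ is conformally formal.
\item $M$ is formal, and there is an embedding of graded algebras $\Phi\colon H^*(M;\R)\to\wedge^*\R^n$ whose image is closed under the Hodge star.
\end{enumerate}
\end{thm}

Thus the existence of such a metric depends only on the real homotopy type. None of the obstructions of the smooth theory which come from the tangent bundle survives. For example, if $k\geq2$, the connected sum of $r$ copies of $\S^k\times\S^k$ satisfies (1) exactly when $2r\leq\binom{2k}{k}$; one obtains $\Phi$ by sending the generators to complementary pairs of basis $k$-vectors.

\subsection{The Clifford product and dimension four}

To exclude uniformly quasiregular maps on $(\S^2\times\S^2)\#(\S^2\times\S^2)$, Kangasniemi uses a stronger property. The manifold is \emph{conformally formal in the Clifford sense} if the algebra above is also closed under a conformally invariant version of the Clifford product, in which each homogeneous component of the product is multiplied by a power of its own length \cite[Section 4]{Ka}. His embedding theorem for this class also has a converse.

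\begin{thm}\label{thm:clifford}
Let $M$ be as in Theorem \ref{thm:main}. Then $M$ is conformally formal in the Clifford sense if and only if $M$ is formal and there is an embedding of graded algebras $H^*(M;\R)\to\wedge^*\R^n$ whose image is closed under the Clifford product.
\end{thm}

In dimension four the conditions are numerical.

\begin{thm}\label{thm:four}
Let $M$ be a closed, connected, oriented, smooth $4$-manifold with $b_1(M)=0$. Then $M$ is conformally formal if and only if $b_2^\pm\leq 3$. It is conformally formal in the Clifford sense if and only if $b_2^\pm\in\{0,1,3\}$.
\end{thm}

So $(\S^2\times\S^2)\#(\S^2\times\S^2)$ is conformally formal, and the Clifford product cannot be removed from the argument of \cite{Ka}. A smooth formal metric would force $b_2^\pm\leq1$ by \cite{Ko}. Up to homeomorphism, the simply connected conformally formal $4$-manifolds are precisely the quasiregularly elliptic ones, as classified by Heikkil\"a and Pankka \cite{HP} using the construction of Piergallini and Zuddas \cite{PZ}.

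\subsection{Measurable coframes}

An $\R^n$-valued $1$-form $\theta=(\theta_1,\dots,\theta_n)$ turns each $\alpha\in\wedge^*\R^n$ into a differential form $\theta^*\alpha$ by the substitution $e_i\mapsto\theta_i$. We define its Jacobian by $\theta_1\wedge\dots\wedge\theta_n=J_\theta\vol$. We call $\theta$ a \emph{coframe} if it is bounded and measurable and $J_\theta$ has a positive essential infimum. The theorems above follow from the next result.

\begin{thm}\label{thm:coframe}
Let $n\geq4$, let $X$ be a formal, simply connected, finite simplicial complex, and let $\Phi\colon H^*(X;\R)\to\wedge^*\R^n$ be an embedding of graded algebras. Let $M$ be a closed, connected, oriented, smooth $n$-manifold, and let $f\colon M\to X$ be continuous. Suppose that some $v\in H^n(X;\R)$ satisfies $\Phi(v)=e_1\wedge\dots\wedge e_n$ and $\int_M f^*v>0$. Then there is a coframe $\theta$ on $M$ such that, for every $a\in H^*(X;\R)$, the form $\theta^*\Phi(a)$ is closed and represents $f^*a$.
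\end{thm}

The closest earlier result is due to Berdnikov, Guth, and Manin \cite{BGM}. They show that a formal, simply connected $n$-manifold whose cohomology embeds in $\wedge^*\R^n$ is \emph{scalable} in the sense of \cite{BM}: its cohomology is represented multiplicatively by bounded closed forms. The pointwise algebraic type of those forms is not controlled, and the top form may vanish or change sign, so they do not define a metric. Theorem \ref{thm:coframe} prescribes the type at almost every point, with uniform nondegeneracy.

The equations $d(\theta^*\alpha)=0$ can be heavily overdetermined. They include the equations of special holonomy.

\begin{cor}\label{cor:holonomy}
A closed, connected, oriented, smooth $4$-manifold has a coframe in which the three standard self-dual $2$-forms are closed if and only if $b_2^+\geq3$. The manifold $\S^3\times\S^4$ has a coframe in which the $G_2$-form and its Hodge dual are closed, and $\mathbb{H}P^2$ has one in which the Cayley form is closed.
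\end{cor}

No such smooth structures exist on $\#^3\C P^2$, $\S^3\times\S^4$, or $\mathbb{H}P^2$; see \cite{Jo}.

One may also ask whether the measurable Riemann mapping theorem extends to bounded measurable almost complex structures on $\C^m$ defined by a closed $(m,0)$-form. To our knowledge this question goes back to Sullivan. Positive results are known under additional regularity; see e.g.\ Hill and Taylor \cite{HT}. Our method gives a negative answer, even if branched coordinates are allowed.

\begin{thm}\label{thm:NN}
For $m\geq2$ there is a coframe $\theta$ on $\C^m=\R^{2m}$ such that $\theta^*\alpha$ is closed for all $\alpha$ of degree at least two, and such that $\Omega=\theta^*(dz_1\wedge\dots\wedge dz_m)$ has the following property. Every locally integrable solution $u$ of $d(u\Omega)=0$ near the origin is almost everywhere constant on an open set whose closure contains the origin.
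\end{thm}

\subsection{A remark on the first Betti number}

We do not obtain a classification when $b_1>0$, and Theorem \ref{thm:main} is false there as stated. Let $M$ be the connected sum of $\T^n$ and a homology sphere which is not simply connected. Then $M$ satisfies (3). If it were conformally formal, then by \cite[Lemma 3.4]{Ka} the $n$-harmonic $1$-forms would integrate to a quasiregular map $M\to\T^n$ of degree one. Such a map is a homeomorphism, which is impossible.

\subsection{Structure of this paper}

The proof of Theorem \ref{thm:coframe} has two independent parts. The first occupies Sections \ref{sect:prelim}--\ref{sect:positive}. It converts a closed $\R^n$-valued form of positive total Jacobian on a John domain into a coframe, without changing the cohomological behavior of its minors of order at least two. Regions of negative Jacobian are removed by surgery. Each surgery leaves dislocations along which the form has rank one, so that these minors do not see them. The dislocations lie in small standard pieces, on which the process is repeated.

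The second part is Section \ref{sect:topology}, where rational homotopy theory supplies the initial form on a John domain of full measure. The results stated above are deduced in Section \ref{sect:proofs}.

\section{Coframes and John domains}\label{sect:prelim}

This section fixes the terminology for the first part. Until Section \ref{sect:proofs} we assume that $n\geq4$. We cut the simplices of a smooth triangulation of $M$ into cubes, and give each cube the metric of $[0,1]^n$. This is a bilipschitz change of metric, and it lets us speak of dyadic cubes in $M$. Volume is denoted by $\abs{\cdot}$.

All differentials are weak. We use the standard calculus of \emph{flat forms}, that is, of bounded forms with bounded differential \cite{Wh}. In particular, a bounded closed $1$-form is locally the differential of a Lipschitz function.

\begin{defn}
Let $\theta,\theta'$ be bounded measurable $\R^n$-valued $1$-forms on an open set $U\subset M$. We call $\theta$ \emph{admissible} if $\theta^*\alpha$ is closed for all $\alpha\in\wedge^k\R^n$ and all $k\geq2$. We write $\theta\sim\theta'$ on $U$ if
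\[
 \int_U(\theta^*\alpha-\theta'^*\alpha)\wedge\zeta=0
\]
for all $k\geq2$, all $\alpha\in\wedge^k\R^n$, and all bounded closed $(n-k)$-forms $\zeta$ on $U$.
\end{defn}

The relation $\sim$ is an equivalence relation which preserves $\int_UJ_\theta$ and passes to bounded almost everywhere limits. If $\theta\sim\theta'$ on each of countably many disjoint open subsets of $U$, and $\theta=\theta'$ almost everywhere on the rest of $U$, then $\theta\sim\theta'$ on $U$. Finally, suppose that $\theta\sim\theta'$ on $M$ and that $\theta^*\alpha$ is closed, where $\deg\alpha\geq2$. Testing against smooth exact and smooth closed forms shows that $\theta'^*\alpha$ is closed and lies in the same cohomology class.

Write $\delta_U(x)=\min(1,\dist(x,M\setminus U))$.

\begin{lemma}\label{lem:equiv}
We have $\theta\sim\theta'$ on $U$ in each of the following cases.
\begin{enumerate}
\item The form $\theta$ is closed, and $\theta'=\theta+du$ with $du$ bounded and $\abs{u}\leq C\delta_U$.
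\item The set $U$ is an open cube, both forms are admissible, and they agree outside a compact subset of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), expanding the products gives $\theta'^*\alpha-\theta^*\alpha=d\xi$ with $\abs{\xi}\leq C\delta_U$. The function $\chi=\min(1,(\delta_U/\eps-1)_+)$ has compact support in $U$, so
\[
 \Bigl|\int_U\chi\,d\xi\wedge\zeta\Bigr|
 =\Bigl|\int_U d\chi\wedge\xi\wedge\zeta\Bigr|
 \leq C\,\abs{\{x\in U:\delta_U(x)\leq2\eps\}}.
\]
This tends to zero with $\eps$.

In case (2), the form $\theta^*\alpha-\theta'^*\alpha$ is closed and compactly supported. If $k<n$, then $\zeta$ is exact, and the integral vanishes. If $k=n$, then $\zeta$ is constant. Since $n\geq4$, we may write $\alpha=\alpha_1\wedge\alpha_2$ with both factors of degree at least two. The previous case then applies to both terms of
\[
 (\theta^*\alpha_1-\theta'^*\alpha_1)\wedge\theta^*\alpha_2
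 +\theta'^*\alpha_1\wedge(\theta^*\alpha_2-\theta'^*\alpha_2).\qedhere
\]
\end{proof}

\begin{defn}
An open set $U\subset M$ is a \emph{$\Lambda$-John domain} if there is a point $x_0\in U$ such that every $x\in U$ is joined to $x_0$ by a path $\gamma$, parametrized by arc length from $x$, with $t\leq\Lambda\delta_U(\gamma(t))$ for all $t$. A \emph{$\Lambda$-datum} is a pair $(U,\theta)$, where $U$ is a $\Lambda$-John domain and $\theta$ is a closed $\R^n$-valued $1$-form on $U$ with
\[
 \abs{\theta}\leq\Lambda,\qquad \int_UJ_\theta\geq\Lambda^{-1}\abs{U}.
\]
\end{defn}

\section{Surgery in a cube}\label{sect:surgery}

Here we carry out the basic step of the construction. It begins with Alexander's device \cite{Al} of replacing a reversed simplex by its complement, and continues with a cancellation modeled on Hopf's treatment of preimages of opposite sign. For piecewise linear (PL) topology we refer to \cite{RS}.

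\begin{lemma}\label{lem:surgery}
There is a constant $\Lambda_0=\Lambda_0(n)$ with the following property. Let $Q$ be a dyadic cube, and let $F\colon Q\to\R^n$ be affine on the simplices of a finite triangulation, with $J_{dF}\neq0$ on each $n$-simplex and $\int_QJ_{dF}>0$. Then there are an admissible form $\theta$ on $\inter Q$ and finitely many disjoint domains $T_j\Subset\inter Q$ such that
\begin{enumerate}
\item near $\partial Q$ we have $\theta=dF'$, where $F'$ is Lipschitz and $F'=F$ on $\partial Q$;
\item each $(T_j,\theta)$ is a $\Lambda_0$-datum, and $\sum_j\abs{T_j}\leq\abs{Q}/2$;
\item $J_\theta$ has a positive essential infimum on $Q\setminus\bigcup_jT_j$.
\end{enumerate}
\end{lemma}

Note that admissibility and (1) imply $\theta\sim dF$ on $\inter Q$. To see this, extend $F'$ to a Lipschitz map on $Q$ and apply both parts of Lemma \ref{lem:equiv}.

\begin{proof}
\emph{Step 1: trading negative simplices for handles.}
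Take a cubical grid of side $\eps$ in $\R^n$. Its preimage under $F$ cuts the simplices of negative Jacobian into convex cells $\sigma_i$, and each $F(\sigma_i)$ lies in a grid cube. Let $C_i$ be the concentric cube of side $\eps(1+\eps)$. As $\eps\to0$, the sum $\sum_i\abs{C_i}$ tends to the integral of the negative part of $J_{dF}$, which is smaller than the integral of the positive part. For small $\eps$ we can therefore choose disjoint closed parallelepipeds $V_i$, in the interiors of the positive simplices, such that $F(V_i)$ is a translate of $C_i$.

Let $H_i\subset\inter\sigma_i$ be a smaller homothetic copy of $\sigma_i$. The map $F|_{\partial\sigma_i}$ extends to a PL homeomorphism of shells
\[
 F'\colon\sigma_i\setminus\inter H_i\to C_i\setminus\inter F(\sigma_i).
\]
The maps $F$ and $F'$ send the inner side of $\partial\sigma_i$ to opposite sides of $F(\partial\sigma_i)$, so $F'$ preserves orientation. On the positive simplices put $F'=F$.

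Remove the interiors of all $H_i$ and $V_i$ from $Q$. Glue $\partial H_i$ to $\partial V_i$ by identifying points whose $F'$-images correspond under the translation. Denote the resulting manifold by $Q'$, and the glued sphere by $\Sigma_i$. Up to this translation, one side of $\Sigma_i$ is mapped inside $C_i$ and the other side outside $C_i$. Hence $Q'$ is oriented, and $dF'$ defines a closed form $\theta'$ on $Q'$ which is piecewise constant and has positive Jacobian.

Away from a polyhedron of codimension two, the local primitives of $\theta'$ are PL charts whose transition maps are translations. They define a flat metric in which $\theta'$ is orthonormal.

\emph{Step 2: cancelling the handles.}
In the flat part of $\inter Q'$, choose disjoint smooth simple closed curves $\gamma_i$. We require that $\gamma_i$ cross $\Sigma_i$ once, along a segment perpendicular to a face of $C_i$, and miss the other spheres. This is possible because a set of codimension two does not separate. We now treat each index separately and omit it from the notation.

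Let $L$ be a large integer, and put
\[
 D=[-1,1]^{n-1},\qquad \Pi=[0,L]\times[-1,1],\qquad s=\frac{\operatorname{length}\gamma}{2L+4}.
\]
Approximating a thin tubular neighborhood of $\gamma$ gives a PL embedding $t\colon\partial\Pi\times D\to Q'$ which locally multiplies distances by factors between $s/2$ and $2s$. We arrange that it is linear near $\Sigma$, and that it meets $\Sigma$ in the single cross-section over $(1/2,-1)\in\partial\Pi$. For large $L$ the tubes are disjoint. Replace each tube by the \emph{ring} $\Pi\times\partial D$, glued in by $t$, and call the result $Q''$.

We claim that $Q''$ is again a cube, in which the rings can be put in a good position. Let $I\subset\partial\Pi$ be a short interval around $(1/2,-1)$. Choose a bicollar $I\times\Sigma$ which meets the tube in $t(I\times D)$, compatibly with the product structures. The complement in $\Sigma$ of the open cross-section is a PL ball. So the rest of the bicollar is a copy of $I\times D$, attached to the ring along $I\times\partial D$. Let $W\subset Q''$ be the union of this copy and the ring.

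Fix a PL identification of $[-1,1]\times\partial D$ with $3D\setminus\inter D$ which sends $(-1,y)$ to $y$. Then
\[
 W=\bigl([0,L]\times(3D\setminus\inter D)\bigr)\cup(I\times D)\subset[0,L]\times3D.
\]
This is a pipe with one plug, and hence a PL ball. The complement of the balls $W$ in $Q''$ is also a subset of $Q$. Its complement there consists, for each index, of $H$ and $V$ with collars attached, joined by one $1$-handle. These sets are disjoint PL balls in $\inter Q$. By coning, we obtain a PL homeomorphism $Q''\to Q$ which is the identity near $\partial Q$.

Fix disjoint smooth arcs in $\inter Q$, independent of $L$, whose lengths are half those of the curves $\gamma$. For large $L$, each arc has along it a PL tube $[0,L]\times3D\to\inter Q$ which locally multiplies distances by factors between $s/2$ and $2s$. These tubes can be taken disjoint, and with either orientation. By the PL disc theorem, we may assume that the homeomorphism $Q''\to Q$ agrees with these embeddings on the balls $W$. We use it to identify $Q''$ with $Q$. Each ring has volume $O(Ls^n)$, so for large $L$ the rings occupy less than half of $Q$.

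\emph{Step 3: the form on a ring.}
Outside the rings put $\theta=\theta'$. Let $A=[1,L-1]\times\{0\}$. The rectangle $\Pi$ cut open along $A$ has coordinates $(u,\rho)\in\partial\Pi\times[0,1]$ which are locally bilipschitz with an absolute constant, with $(u,\rho)=(z,1)$ for $z\in\partial\Pi$ and $\rho=0$ along the cut.

For $1\leq j\leq L-2$ let $p_j=(j+1/2,0)$. Fix an absolute constant $0<\eps_0<1/8$ such that $\rho<1/2$ on the discs $B(p_j,2\eps_0)$. Let $\kappa\colon\Pi\to\Pi$ be the identity outside these discs. On each of them let $\kappa$ be a fixed radial Lipschitz map which collapses $B(p_j,\eps_0)$ to $p_j$. Define
\[
 \Psi\colon(\Pi\setminus A)\times\partial D\to Q',\qquad
 \Psi(z,y)=t\bigl(u(\kappa z),\,(2\rho(z)-1)_+\,y\bigr),
\]
where $u(p_j)$ is taken on the side of the cut containing $z$. Put $\theta=\Psi^*\theta'$ on the ring.

The map $\Psi$ agrees with the gluing map on $\partial\Pi\times\partial D$. Hence $\theta$ is closed away from the sets $A\times\partial D$. In a neighborhood of such a set, $\Psi$ takes values in a curve. There $\theta$ has rank at most one, and $\theta^*\alpha=0$ whenever $\deg\alpha\geq2$. Thus $\theta$ is admissible in $\inter Q$. Moreover, $\theta=0$ on $B(p_j,\eps_0)\times\partial D$, so $\theta$ is closed there as well.

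\emph{Step 4: the pieces.}
Let $A'=A\setminus\bigcup_jB(p_j,\eps_0)$, and for $0\leq j\leq L-1$ put
\[
 T_j=\Bigl(\bigl((j,j+1)\times(-1,1)\bigr)\setminus A'\Bigr)\times\partial D.
\]
The first factor is a square, or a square whose two halves communicate through a window of fixed size. So, after scaling by $1/s$, the sets $T_j\subset Q$ are uniformly locally bilipschitz images of two fixed John domains. They cover the ring up to a null set, and $\theta$ is closed on each of them.

Both $t$ and the embedding of the ring in $Q$ have scale $s$, so $\abs{\theta}\leq C(n)$ on the ring. We have $J_\theta=0$ where $\rho<1/2$. The map $\Psi$ takes the set $\{\rho>1/2\}$ homeomorphically onto the tube minus its core, and it preserves orientation because it extends the gluing map. Therefore $J_\theta\geq0$, with $J_\theta\geq c(n)>0$ where $\rho\geq3/4$. The last set contains a definite proportion of every $T_j$. This proves (2). Properties (1) and (3) follow from Steps 1 and 2.
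\end{proof}

\section{Making the Jacobian positive}\label{sect:positive}

The aim of this section is the following statement, which completes the first part of the proof.

\begin{prop}\label{prop:positive}
If $(U,\theta)$ is a $\Lambda$-datum for some $\Lambda$, then there is a coframe $\theta'$ on $U$ with $\theta'\sim\theta$.
\end{prop}

We first apply Lemma \ref{lem:surgery} in all Whitney cubes of $U$ at once. The volume is distributed among the cubes by the chain argument familiar from the divergence equation on John domains; compare \cite{DRS}.

\begin{lemma}\label{lem:onestep}
For every $\Lambda$ there is a constant $K=K(\Lambda,M)$ with the following property. Given a $\Lambda$-datum $(U,\theta)$, there are a form $\theta'\sim\theta$ on $U$ and countably many disjoint domains $T_j\subset U$ such that each $(T_j,\theta')$ is a $\Lambda_0$-datum, $\sum_j\abs{T_j}\leq\abs{U}/2$, and
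\[
 \abs{\theta'}\leq K,\qquad J_{\theta'}\geq K^{-1}\qquad\text{a.e.\ on }U\setminus\textstyle\bigcup_jT_j.
\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\Lambda$ and $M$. Decompose $U$ into the maximal dyadic cubes $Q$ with $\dist(Q,M\setminus U)\geq\diam Q$. The side length $\ell(Q)$ is comparable to $\delta_U$ on $Q$, so cubes which touch have comparable sizes. Two cubes are \emph{adjacent} if their intersection is a facet of one of them.

Fix a cube $Q_0$ containing $x_0$. Join each $Q$ to $Q_0$ by a chain of distinct, consecutively adjacent cubes, all of which meet a John path starting at the center of $Q$. If $Q'$ belongs to this chain, the John condition shows that $Q$ lies within distance $C\ell(Q')$ of $Q'$, and that $\ell(Q)\leq C\ell(Q')$. Consequently
\begin{equation}\label{eq:shadow}
 \sum_{Q:\ Q'\text{ is in the chain of }Q}\abs{Q}\leq C\abs{Q'}.
\end{equation}

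\emph{Step 1: distributing the volume.}
For each adjacent pair choose a small cube $P$, centered at the center $z$ of the common facet and bisected by it. We take these cubes disjoint and comparable in size to the pair. On $P$ write $\theta=dF$. Replace $F$ by $F+\chi(F(z)-F)$, where $\chi$ is a cutoff function supported in $P$ and equal to $1$ on $P/2$. By Lemma \ref{lem:equiv}(1), we may thus assume that $\theta=0$ on every $P/2$, and still $\abs{\theta}\leq C$.

Let $\eta\geq\Lambda^{-1}$ be the mean of $J_\theta$ over $U$, and put $m_Q=\eta\abs{Q}-\int_QJ_\theta$. Then $\abs{m_Q}\leq C\abs{Q}$ and $\sum_Qm_Q=0$. For every $Q$, send the amount $m_Q$ from $Q_0$ to $Q$ along its chain. The net gain of each cube $Q$, including $Q_0$, is $m_Q$. By \eqref{eq:shadow}, the net amount $\tau$ which passes between an adjacent pair satisfies $\abs{\tau}\leq C\abs{P}$.

Fix a smooth map $b\colon\R^n\to\R^n$, supported in $(-1/4,1/4)^n$, whose Jacobian has integral $1$ over the upper half-space. Its integral over the lower half-space is then $-1$. In each $P$ choose oriented coordinates in which the net amount $\tau\geq0$ passes upwards, and add to $\theta$ the differential of
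\[
 x\mapsto\tau^{1/n}\,b\bigl((x-z)/\ell(P)\bigr).
\]
The resulting form $\theta^{(1)}$ is closed and bounded by $C$. It is equivalent to $\theta$ by Lemma \ref{lem:equiv}(1), and $\int_QJ_{\theta^{(1)}}=\eta\abs{Q}$ for all $Q$.

\emph{Step 2: discretization.}
Divide every $Q$ into cubes of side $2^{-m}\ell(Q)$, and triangulate $U$ by barycentric subdivision of the resulting cell structure. The shapes of the simplices, and their number at each vertex, are controlled independently of $m$. For fixed $m$, only finitely many triangulations of the cubes $Q$ occur up to scaling.

Replace the local primitives of $\theta^{(1)}$ by their piecewise affine interpolations. Next, enumerate the vertices and perturb their values one at a time, each by at most the local mesh size $h$. We choose the new value at distance at least $ch$ from the affine span of the values at the earlier vertices of each $n$-simplex containing the vertex. This is possible since only boundedly many proper affine subspaces must be avoided. Local primitives differ by constants, so this defines a closed form $\theta^{(2)}=\theta^{(1)}+du$ with
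\[
 \abs{\theta^{(2)}}\leq C,\qquad\abs{J_{\theta^{(2)}}}\geq c,\qquad
 \abs{u}\leq C2^{-m}\ell(Q)\ \text{ on }Q.
\]
By Stokes' theorem, the integral of the Jacobian over $Q$ has changed by at most $C2^{-m}\abs{Q}$. Fix $m$ so large that $\int_QJ_{\theta^{(2)}}\geq\abs{Q}/(2\Lambda)$. Again $\theta^{(2)}\sim\theta$.

\emph{Step 3: surgery with uniform bounds.}
After rescaling, the primitive of $\theta^{(2)}$ on $Q$ is a map $F\colon[0,1]^n\to\R^n$ which is affine on the simplices of one of finitely many triangulations and satisfies
\[
 F(0)=0,\qquad\abs{dF}\leq C,\qquad\abs{J_{dF}}\geq c,\qquad\int J_{dF}\geq\frac1{2\Lambda}.
\]
For each triangulation, these maps form a compact subset of a finite-dimensional space.

Let $\theta_F$ be given by Lemma \ref{lem:surgery}. Choose a cutoff function $\chi$ which equals $1$ near the boundary of the cube, and whose support lies in the region where $\theta_F=dF'$ and misses the closures of the pieces $T_j$. For all $\widetilde F$ close to $F$, the form $\theta_F+d(\chi(\widetilde F-F))$ satisfies the conclusions of Lemma \ref{lem:surgery} for $\widetilde F$. It has the same pieces, a uniform upper bound, and a uniform positive lower bound for the Jacobian outside the pieces. By compactness, the bounds can be taken to be $K$ and $K^{-1}$ for the whole family. Scaling back, we replace $\theta^{(2)}$ on each $\inter Q$ by an equivalent form of this kind.
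\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:positive}]
Apply Lemma \ref{lem:onestep} to $(U,\theta)$, then to each of the resulting $\Lambda_0$-data, and so on. Let $K$ be the largest of $\Lambda_0$, $K(\Lambda,M)$, and $K(\Lambda_0,M)$. After $i\geq1$ rounds, the form is equivalent to $\theta$ and bounded by $K$. Outside a set of measure at most $2^{-i}\abs{U}$, its Jacobian is at least $K^{-1}$ and it is never changed again. The forms therefore converge boundedly almost everywhere to a coframe equivalent to $\theta$.
\end{proof}

\section{Realizing the cohomology classes}\label{sect:topology}

We turn to the topological part. Throughout this section, $X$, $\Phi$, $M$, and $f$ are as in Theorem \ref{thm:coframe}.

\begin{prop}\label{prop:initial}
There are a John domain $U\subset M$ of full measure and a bounded closed $\R^n$-valued $1$-form $\theta$ on $U$ such that, for every $a\in H^*(X;\R)$, the form $\theta^*\Phi(a)$ is closed on $M$ and represents $f^*a$.
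\end{prop}

We attach a copy of $\R^n$ to $X$ and construct a self-map under which almost every point eventually falls into $\R^n$. The form $\theta$ is a rescaled pullback of $dx$. Rescaled limits of pullbacks are used by Berdnikov and Manin \cite{BM}, and the idea of combining $\Phi$ with the shadowing principle to produce efficient self-maps is taken from \cite{BGM}.

\subsection{Input from rational homotopy theory}

Simplicial complexes carry the path metric in which all simplices are regular with unit edges, and $\Omega^*$ denotes flat forms. Let $m_X\colon\cM\to\Omega^*(X)$ be a real minimal model. It is generated in degrees at least two.

Since $X$ is formal, the bigraded model of Halperin and Stasheff \cite{HS} provides a homomorphism $\mu\colon\cM\to H^*(X;\R)$ inducing the same isomorphism in cohomology as $m_X$, and automorphisms $\lambda_t$ of $\cM$ with $\mu\lambda_t=t^k\mu$ in degree $k$. For a suitable integer $p\geq2$, there is a Lipschitz map $r\colon X\to X$ such that $r^*m_X$ is homotopic to $m_X\lambda_p$; see \cite{Sh,Ma22}. We fix $p$ and $r$, with $r$ cellular, and also write $p$ for the dilation $x\mapsto px$ of $\R^n$.

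A homomorphism from $\cM$ to an algebra of forms is \emph{bounded by $L$} if the images of a fixed finite set of generators for the degrees up to $n+2$ have supremum norm at most $L$. We use the following case of Manin's shadowing principle \cite[Theorem 4.1]{Ma19}; for flat forms see \cite{BM}.

\begin{thm}[Manin]\label{thm:shadow}
For every $L$ there is a constant $C=C(L,n,X,m_X)$ with the following property. Let $(K,K_0)$ be a finite simplicial pair of dimension at most $n+1$, and let $f_0\colon K\to X$ be a Lipschitz map which is $L$-Lipschitz on $K_0$. Let $\varphi\colon\cM\to\Omega^*(K)$ be a homomorphism bounded by $L$, which agrees with $f_0^*m_X$ on $K_0$ and is homotopic to it relative to $K_0$. Then there are a $C$-Lipschitz map $f_1\colon K\to X$, equal to $f_0$ on $K_0$, and a homotopy $\cM\to\Omega^*(K\times[0,1])$ from $f_1^*m_X$ to $\varphi$ which is bounded by $C$.
\end{thm}

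Let $E$ be $\R^n$, triangulated by the hyperplanes $x_i\in\eps\Z$ and $x_i-x_j\in\eps\Z$, where $\eps$ is chosen in the next lemma. Dilation by a positive integer $N$ takes each $k$-simplex onto a union of $N^k$ simplices of dimension $k$.

Write $H_k=H_k(X;\R)$. Fix a simplicial cocycle $a_k\in C^k(X;H_k)$ which assigns to each cycle its homology class. Let $\Phi_k\in C^k(E;H_k)$ assign to a simplex $\sigma$ the functional $a\mapsto\int_\sigma\Phi(a)$, where $\Phi(a)$ is viewed as a constant form.

\begin{lemma}\label{lem:G}
For small $\eps$ there are a simplicial map $G\colon E\to X$, a Lipschitz homotopy from $r\circ G$ to $G\circ p$, and bounded cochains $u_k\in C^{k-1}(E;H_k)$ with $\Phi_k=G^*a_k+\delta u_k$ for $k\geq1$.
\end{lemma}

\begin{proof}
The homomorphism $\varphi=\Phi\mu\colon\cM\to\Omega^*(\R^n)$ is bounded and satisfies $p^*\varphi=\varphi\lambda_p$. Let $K$ be a large cube centered at the origin, triangulated at unit scale. As $K$ is contractible, $\varphi|_K$ is homotopic to the pullback of $m_X$ by a constant map. Theorem \ref{thm:shadow} gives a Lipschitz map $G_K\colon K\to X$ and a bounded homotopy from $G_K^*m_X$ to $\varphi$. Here and below, all bounds are independent of $K$.

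On $K'=K/p$ we obtain bounded homotopies
\[
 (rG_K)^*m_X\simeq G_K^*m_X\lambda_p\simeq\varphi\lambda_p=p^*\varphi\simeq(G_Kp)^*m_X.
\]
Together they form a bounded homomorphism $\cM\to\Omega^*(K'\times[0,3])$. Let $f_0$ be any Lipschitz homotopy between the maps $rG_K$ and $G_Kp$ on $K'$. The cohomology of $K'\times[0,3]$ relative to its two ends vanishes in degrees at least two. Hence there is no obstruction to a homotopy, relative to the ends, between our homomorphism and $f_0^*m_X$. Theorem \ref{thm:shadow} now gives a uniformly Lipschitz homotopy from $rG_K$ to $G_Kp$.

For a small $\eps$ independent of $K$, the map $G_K$ is joined to a simplicial approximation by a uniformly Lipschitz homotopy. Replace $G_K$ by this approximation. Apply our homotopies to closed elements of $\cM$ representing a basis of $H^k(X;\R)$, and integrate over the prisms $\sigma\times[0,1]$. By Stokes' theorem, this gives a uniformly bounded primitive of $\Phi_k-G_K^*a_k$. The claim follows by letting $K$ exhaust $\R^n$ and passing to a subsequence.
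\end{proof}

\subsection{The mapping cylinder}

Let $Z\supset E\sqcup X$ be the simplicial mapping cylinder of $G$, and let $\pi\colon Z\to X$ be its simplicial retraction. A simplex of $Z$ is \emph{auxiliary} if it is not contained in $E$. A \emph{finite cylinder} is the union of $X$ and the mapping cylinder of $G$ over a finite subcomplex of $E$. Each finite cylinder deformation retracts to $X$.

A map or homotopy into $Z$ is \emph{bounded} if it is uniformly Lipschitz on simplices or prisms, and takes each of them into a finite cylinder with a uniformly bounded number of simplices. For example, $\pi$ is boundedly homotopic to the identity. Composition and the usual simplex-by-simplex homotopy extension preserve boundedness. So does cellular approximation, since a uniformly Lipschitz image of a simplex misses a ball of definite size in every simplex of larger dimension.

\begin{lemma}\label{lem:omega}
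For $k\geq1$ there are bounded cocycles $\omega_k\in C^k(Z;H_k)$, cohomologous to $\pi^*a_k$ and equal to $\Phi_k$ on $E$, with the following property. For every power $N$ of $p$ there is a bounded cellular map $R\colon Z\to Z$, equal to $x\mapsto Nx$ on $E$, such that
\begin{equation}\label{eq:eigen}
 R^*\omega_k=N^k\omega_k+\delta\beta_k,
\end{equation}
where the cochains $\beta_k$ are bounded and vanish on $E$.
\end{lemma}

\begin{proof}
It suffices to treat $N=p$ and take iterates. By Lemma \ref{lem:G}, the dilation $p\colon E\to Z$ is boundedly homotopic to $Gp$, and hence to $rG=r\pi|_E$. So it extends to a bounded cellular map $R$ which is boundedly homotopic to $r\pi$.

Extend $u_k$ by zero, and put $\omega_k=\pi^*a_k+\delta u_k$. The homotopy, and the fact that $r^*a_k$ is cohomologous to $p^ka_k$, give \eqref{eq:eigen} with $\beta_k$ bounded. Since $p^*\Phi_k=p^k\Phi_k$, the restriction $\beta_k|_E$ is a cocycle. The operator $p^*$ has norm at most $p^{k-1}$ on bounded $(k-1)$-cochains of $E$. Therefore
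\[
 u_k'=\sum_{i=0}^\infty p^{-k(i+1)}(p^*)^i(\beta_k|_E)
\]
is a bounded cocycle on $E$ with $p^ku_k'-p^*u_k'=\beta_k|_E$. Replacing $u_k$ by $u_k+u_k'$ leaves $\omega_k|_E$ unchanged. It replaces $\beta_k$ by $\beta_k+R^*u_k'-p^ku_k'$, which vanishes on $E$.
\end{proof}

For an integral chain $c$, let $\abs{c}$ be the sum of the absolute values of its coefficients, and let $\abs{c}_{\mathrm{aux}}$ be the same sum over the auxiliary simplices. The next lemma is where the injectivity of $\Phi$ is used.

\begin{lemma}\label{lem:fill}
Let $2\leq k\leq n$, and let $c$ be an integral $k$-chain in $Z$ with $\abs{\partial c}\leq AN^{k-1}$ and $\abs{\omega_k(c)}\leq AN^k$. Then there is an integral chain $c'$ such that $c'-c$ is a boundary and
\[
 \abs{c'}\leq CN^k,\qquad\abs{c'}_{\mathrm{aux}}\leq CN^{k-1}.
\]
Here $C$ depends on $A$, but not on $c$ or $N$.
\end{lemma}

\begin{proof}
Every integral boundary $b$ in $Z$ bounds a chain $\Fill(b)$ with $\abs{\Fill(b)}\leq C\abs{b}$: push $b$ into the finite complex $X$ and fill it there.

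Since $\Phi$ is injective, its transpose maps the space of $k$-vectors onto $H_k$. Choose a $k$-vector of size $O(N^k)$ which is mapped to $\omega_k(c)$. Approximate each of its coordinates by the signed volume of a lattice cube in the corresponding coordinate plane. The sum $q$ of these cubes is a chain in $E$ with
\[
 \abs{q}\leq CN^k,\qquad\abs{\partial q}\leq CN^{k-1},\qquad\abs{\omega_k(q)-\omega_k(c)}\leq CN^{k-1}.
\]
The cycle $c-\Fill(\partial c)-q+\Fill(\partial q)$ has a real homology class of size $O(N^{k-1})$. As $H_k(X;\Z)$ is finitely generated, this cycle is homologous to an integral cycle $z$ in $X$ with $\abs{z}\leq CN^{k-1}$. Take
\begin{equation}\label{eq:cprime}
 c'=\Fill(\partial c)+\bigl(q-\Fill(\partial q)\bigr)+z.
\end{equation}
This chain has the required properties.
\end{proof}

\subsection{A self-map which pushes points into Euclidean space}

\begin{lemma}\label{lem:normal}
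If $N$ is a sufficiently large power of $p$, the map $R$ in Lemma \ref{lem:omega} can be chosen with the following properties.
\begin{enumerate}
\item On the $n$-skeleton $Z^{(n)}$, the map $R$ is simplicial from a PL retriangulation of the simplices to the given triangulation of $Z$. Up to isomorphism, only finitely many retriangulations and maps occur on the individual simplices.
\item Each auxiliary edge is mapped, with Lipschitz constant at most $N$, to a path of auxiliary edges.
\item Each auxiliary simplex $\sigma$ of dimension $2\leq k\leq n$ contains in its interior disjoint regular simplices $\Delta_i$ with edge length $1/N$, which occupy at most half of its volume. Each $\Delta_i$ is mapped by a similarity onto an auxiliary $k$-simplex. The rest of $\sigma$ is mapped into $Z^{(k-1)}\cup E$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants denoted by $C$ are independent of $N$. The bounds implicit in the word \emph{bounded} may depend on $N$.

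For $k=1,\dots,n$ in turn, we change $R$ by a bounded cellular homotopy which is stationary on $Z^{(k-1)}\cup E$. If $h$ is the associated chain homotopy, then \eqref{eq:eigen} persists with $\beta_j$ replaced by $\beta_j+\omega_j\circ h$. In particular, $\beta_j$ is unchanged for $j\leq k$. At stage $k$ we achieve (1)--(3) on the $k$-simplices $\sigma$, together with
\begin{equation}\label{eq:induction}
 \abs{R_\#\sigma}\leq CN^k,\qquad\abs{\beta_{k+1}(\sigma)}\leq C.
\end{equation}
These inequalities already hold for simplices of $E$.

\emph{Stage $1$.} Any two vertices of $Z$ are joined by a path of at most $C$ auxiliary edges. Since finite cylinders are simply connected, we can homotope $R$ on an auxiliary edge $\sigma$ to such a path. By the Hurewicz theorem, the chain swept out by the homotopy can be changed by any integral $2$-cycle of $X$. The classes of these cycles form a lattice in $H_2$, so we can arrange that $\abs{\beta_2(\sigma)}\leq C$.

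\emph{Stage $k\geq2$.} Let $\sigma$ be an auxiliary $k$-simplex, and let $c=R_\#\sigma$. The previous stage and \eqref{eq:eigen} give
\[
 \abs{\partial c}\leq CN^{k-1},\qquad
 \abs{\omega_k(c)}=\abs{N^k\omega_k(\sigma)+\beta_k(\partial\sigma)}\leq CN^k.
\]
Let $c'=c+\partial h_\sigma$ be given by Lemma \ref{lem:fill}. After adding a cycle of $X$ to $h_\sigma$, we have $\abs{\beta_{k+1}(\sigma)+\omega_{k+1}(h_\sigma)}\leq C$.

Let $K$ be a finite cylinder containing $R(\sigma)$ and these chains. The relative Hurewicz theorem identifies $\pi_{k+1}(K^{(k+1)},K^{(k)})$ with $C_{k+1}(K;\Z)$. Hence there is a homotopy of $R|_\sigma$, relative to $\partial\sigma$, which sweeps out $h_\sigma$ and ends at a map $\sigma\to K^{(k)}$ with chain $c'$. This gives \eqref{eq:induction}. The remaining homotopies of $R|_\sigma$ take place in $K^{(k)}$, relative to $\partial\sigma$, and do not affect \eqref{eq:induction}.

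We next arrange that the map takes disjoint interior PL balls homeomorphically onto $k$-simplices, takes the rest of $\sigma$ into $K^{(k-1)}$, and uses at most $CN^{k-1}$ balls for auxiliary simplices. If $k\geq3$, this follows from the identification $\pi_k(K^{(k)},K^{(k-1)})=C_k(K;\Z)$ and the bound on $\abs{c'}_{\mathrm{aux}}$.

If $k=2$, note that an edge loop of length $\ell$ in $Z$ bounds a singular disc covering at most $C\ell$ triangles. Indeed, the loop can be pushed into the finite simply connected complex $X$. The loop $R|_{\partial\sigma}$ and the boundaries of the squares in $q$ have length $O(N)$, and we use such discs for the fillings in \eqref{eq:cprime}. The class of $z$ is represented by $O(N)$ spheres from a fixed finite list. Joining these discs, squares, and spheres by edge paths gives a disc of the required kind, with boundary $R|_{\partial\sigma}$ and chain $c'$. We choose $K$ to contain it. It is homotopic to our map in $K^{(2)}$, relative to the boundary, because $\pi_2(K^{(2)})$ is the group of $2$-cycles.

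The interior of $\sigma$ has room for a fixed multiple of $N^k$ disjoint regular simplices of edge length $1/N$. So for large $N$ the disc theorem lets us move the $O(N^{k-1})$ balls over auxiliary simplices to simplices $\Delta_i$ as in (3), and make the map a similarity on each. Relative simplicial approximation \cite{Ze} makes the map simplicial on the rest of $\sigma$, with values in $K^{(k-1)}\cup(K\cap E)^{(k)}$.

It remains to check uniformity in $\sigma$. For fixed $N$, the map $R$ and the cochain $\beta_{k+1}$ are bounded. Hence $K$, $c'$, and $h_\sigma$ can be taken of bounded size, and there are finitely many possibilities for them and for $R|_{\partial\sigma}$, up to isomorphism. By the Arzel\`a--Ascoli theorem, in each case the maps $R|_\sigma$ are joined to finitely many representatives by uniformly Lipschitz homotopies in $K^{(k)}$, relative to $\partial\sigma$. We make the construction once for each representative. This gives (1) and a bounded homotopy, which we extend over the higher skeleta.
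\end{proof}

\subsection{Proof of Proposition \ref{prop:initial}}

Fix $N$ and $R$ as in Lemma \ref{lem:normal}. From now on, constants may depend on $N$. We may assume that $f$ is simplicial on a triangulation of $M$. Put
\[
 B=E\cup Z^{(1)},\qquad f_j=R^j\circ f\colon M\to Z^{(n)},\qquad
 B_j=f_j^{-1}(B),\qquad U=\bigcup_{j\geq0}B_j.
\]
Since $R(B)\subset B$, the sets $B_j$ increase. The \emph{carrier} of a point is the smallest simplex containing it.

As long as an orbit of $R$ stays outside $B$, each step either applies one of the similarities of ratio $N$ or lowers the dimension of the carrier. The latter happens at most $n$ times. On $B$, the map $R^j$ is $CN^j$-Lipschitz. Therefore
\begin{equation}\label{eq:lip}
 \operatorname{Lip}(f_j)\leq CN^j.
\end{equation}

\emph{The set $U$ is open.}
A point of $Z^{(n)}\setminus B$ which is close to $B$ is close to the boundary of its carrier, and so lies outside the simplices $\Delta_i$. Its image lies in $E$ or has a carrier of smaller dimension, and is again close to $B$. Hence $R^n$ maps a uniform neighborhood of $B$ into $B$. With \eqref{eq:lip}, this gives
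\begin{equation}\label{eq:clearance}
 \delta_U\geq cN^{-j}\quad\text{on }B_j,
\end{equation}
and shows that $B_j$ lies in the interior of $B_{j+n}$.

\emph{The set $U$ has full measure.}
Let $S\subset Z^{(n)}$ be the set of points whose orbits never enter $B$. Let $d_k$ be the supremum of the relative $k$-dimensional measures of $S$ in the $k$-simplices. Then $d_0=d_1=0$. Suppose that $d_i=0$ for $i<k$. A simplicial surjection between simplices pulls null sets back to null sets. So Lemma \ref{lem:normal}(3) gives $d_k\leq d_k/2$, and $d_k=0$. It follows that $M\setminus U=f^{-1}(S)$ is null.

\emph{The set $U$ is a John domain.}
Let $x\in B_j\setminus B_{j-1}$, where $j\geq1$. We claim that $x$ is joined to $B_{j-1}$ by a path in $B_j$ of length at most $CN^{-j}$.

Let $\sigma$ be the carrier of $y=f_{j-1}(x)$. The smallest simplex of the retriangulation of $\sigma$ containing $y$ is mapped into $B$, and so are all edges of this retriangulation. Hence $y$ is joined to a vertex of $\sigma$ by a path of bounded length in $\sigma\cap R^{-1}(B)$.

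A simplicial surjection between simplices has an affine section through any given point. Composing such sections along the orbit of $x$ gives a section $\sigma\to M$ of $f_{j-1}$ which takes $y$ to $x$. All but at most $n+1$ of the factors are similarities of ratio $1/N$, and the others are uniformly Lipschitz. The section is thus $CN^{-j}$-Lipschitz, and it carries the path above to the required one.

Concatenate these paths until $B_0$ is reached. The set $B_0$ is a subcomplex of $M$ containing the $1$-skeleton, so we can continue inside it to a fixed vertex, along a path of bounded length. At any point of the portion constructed in $B_i$, the length traveled so far is at most $CN^{-i}$. By \eqref{eq:clearance}, this is the John condition.

\emph{The form $\theta$.}
Let $\theta_B$ be $dx$ on $E$ and zero on the auxiliary edges. It has local Lipschitz primitives on $B$, and $R^*\theta_B=N\theta_B$ by Lemma \ref{lem:normal}(2). Therefore
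\[
 \theta=N^{-j}f_j^*\theta_B\quad\text{on }B_j
\]
defines a closed form on $U$. It is bounded by \eqref{eq:lip}.

Let $a\in H^k(X;\R)$. We may assume that $k\geq2$. Let $w$ be the Whitney form of the cocycle $\langle a,\omega_k\rangle$. It is a bounded closed form on $Z$. It equals $\Phi(a)$ on $E$, since Whitney interpolation reproduces constant forms, and its restriction to every edge is zero. The forms $N^{-jk}f_j^*w$ are closed on $M$. They are uniformly bounded by \eqref{eq:lip}, and they represent $f^*a$ by \eqref{eq:eigen}. Almost everywhere on $B_j$ they equal $\theta^*\Phi(a)$. Hence they converge boundedly almost everywhere to $\theta^*\Phi(a)$, which is therefore closed and represents $f^*a$. \qed

\section{Proofs of the main results}\label{sect:proofs}

We now combine the two parts.

\begin{proof}[Proof of Theorem \ref{thm:coframe}]
Let $(U,\theta)$ be given by Proposition \ref{prop:initial}. Since $\int_UJ_\theta=\int_Mf^*v>0$, this is a $\Lambda$-datum for some $\Lambda$. Proposition \ref{prop:positive} gives a coframe $\theta'\sim\theta$ on $U$, and hence on $M$. As $H^1(X;\R)=0$, every nonzero class of positive degree has degree at least two. So $\theta'^*\Phi(a)$ is closed and cohomologous to $\theta^*\Phi(a)$ for all $a$.
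\end{proof}

\subsection{Formal metrics and conformal formality}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:clifford}]
All conditions in both theorems hold for rational homology spheres. We exclude these, and may therefore assume that $n\geq4$.

(1)$\Rightarrow$(2). Let $g$ be formal, and let $\omega$ be a harmonic $k$-form. Then $\omega\wedge\star_g\omega=\abs{\omega}_g^2\vol_g$ is harmonic, so $\abs{\omega}_g$ is constant. Thus $\omega$ solves \eqref{eq:pharm} if $0<k<n$. Each class contains exactly one solution of \eqref{eq:pharm} by \cite[Lemma 6.2]{Ka}, so the solutions are exactly the harmonic forms. Together with the constants and the multiples of $\vol_g$, they form an algebra.

(2)$\Rightarrow$(3). The embedding is \cite[Theorem 1.4]{Ka}. By \cite[Lemmas 6.1--6.3]{Ka}, the algebra of solutions and the algebra of smooth forms both include quasi-isomorphically into one commutative differential graded algebra of Sobolev forms. The first of them has zero differential. So $M$ is formal over $\R$, which is equivalent to formality over $\Q$ \cite{Su77,HS}.

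(3)$\Rightarrow$(1). Attach finitely many $2$-cells to $M$ to obtain a simply connected complex $X_1$. Since $b_1(M)=0$, the map $H_2(X_1;\Q)\to H_2(X_1,M;\Q)$ is onto. By the Hurewicz theorem, there are $2$-spheres in $X_1$ whose classes map to a basis of the target. Attach $3$-cells along them. Up to homotopy equivalence, this gives a finite simply connected simplicial complex $X$ and a map $f\colon M\to X$ inducing an isomorphism in rational cohomology. In particular, $X$ is formal.

Identify the two cohomology algebras by $f^*$. After composing $\Phi$ with a reflection if necessary, we may apply Theorem \ref{thm:coframe}. Let $g=\theta_1^2+\dots+\theta_n^2$ for the resulting coframe. This is a bounded measurable metric, and $\star_g\theta^*\alpha=\theta^*(\star\alpha)$. Since the image of $\Phi$ is closed under $\star$, all forms $\theta^*\Phi(a)$ are harmonic. They represent all cohomology classes, so there are no other harmonic forms. They form an algebra, which proves Theorem \ref{thm:main}.

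For Theorem \ref{thm:clifford}, necessity follows from the formality proved above and \cite[Theorem 1.6]{Ka}. Conversely, suppose that $M$ is formal and that the image of $\Phi$ is closed under the Clifford product. The image contains the volume element, and in each degree $\star$ is Clifford multiplication by this element up to sign. So (3) holds, and we obtain $\theta$ and $g$ as above. The map $\theta^*$ preserves Clifford products. Each homogeneous component of the Clifford product of two harmonic forms is therefore harmonic and of constant length, and stays harmonic when multiplied by a power of that length.
\end{proof}

Complex linear combinations of these harmonic forms also have constant length, and \cite[Lemma 6.2]{Ka} holds with complex coefficients. Hence the real and complex notions of conformal formality in \cite{Ka} define the same class of manifolds when $b_1=0$.

\begin{proof}[Proof of Theorem \ref{thm:four}]
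The conditions are necessary by \cite[Corollary 7.3 and Lemma 7.4]{Ka}. For sufficiency, note first that $M$ is formal. Indeed, the complex $X$ above is simply connected and has no rational cohomology above degree four, and such spaces are formal \cite{HS}.

If $b_2^\pm\leq3$, choose spaces $V^+$ and $V^-$ of self-dual and anti-self-dual elements of $\wedge^2\R^4$ with $\dim V^\pm=b_2^\pm$. Diagonalizing the intersection form identifies $H^*(M;\R)$ with
\[
 \R\oplus V^+\oplus V^-\oplus\wedge^4\R^4,
\]
which is closed under $\star$. The even Clifford algebra of $\R^4$ is the direct sum of two copies of the quaternions. Their units span $\R\oplus\wedge^4\R^4$, and their imaginary parts are the two eigenspaces of $\star$ in $\wedge^2\R^4$. A subspace of the quaternions spanned by $1$ and an imaginary subspace of dimension $0$, $1$, or $3$ is a subalgebra. The claim now follows from Theorems \ref{thm:main} and \ref{thm:clifford}.
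\end{proof}

\subsection{Special holonomy and almost complex structures}

\begin{proof}[Proof of Corollary \ref{cor:holonomy}]
Three closed forms as in the statement span a positive definite subspace of $H^2(M;\R)$, so $b_2^+\geq3$. Conversely, if $b_2^+\geq3$, there is a map of positive degree from $M$ to $X=\#^3\C P^2$ by \cite{PZ}. The cohomology of $X$ is isomorphic to the subalgebra generated by the self-dual $2$-forms, and Theorem \ref{thm:coframe} applies.

The $G_2$-form and its dual generate a copy of $H^*(\S^3\times\S^4;\R)$ in $\wedge^*\R^7$, and the Cayley form generates a copy of $H^*(\mathbb{H}P^2;\R)$ in $\wedge^*\R^8$. Both manifolds are formal, and we apply Theorem \ref{thm:coframe} to their identity maps.
\end{proof}

The last proof combines Proposition \ref{prop:positive} with the classical Volterra construction of a dislocation loop.

\begin{proof}[Proof of Theorem \ref{thm:NN}]
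Let $n=2m$, write $x=(x',x_n)$, and put
\[
 T=\{1<\abs{x'}<3,\ \abs{x_n}<2\},\qquad S=\{\abs{x'}=2,\ \abs{x_n}\leq1\}.
\]
Let $\psi$ be a smooth function which vanishes near $S$ and equals $1$ outside a compact subset of $T$. Let $\chi\in C_c^\infty(-1,1)$ have integral $1$. For $b\in\R^n$ define
\[
 \theta_b=d(\psi x',x_n)+\mathbf{1}_{\{\abs{x'}<2\}}\,\chi(x_n)\,b\,dx_n.
\]
This form is closed away from $S$ and has rank at most one near $S$, so it is admissible. For $b=0$, the integral of its Jacobian over $T$ is $\abs{T}$. Hence, for small $b$, this integral is positive and $\theta_b$ is a coframe outside $T$.

Apply Proposition \ref{prop:positive} to the John domain $T\setminus S$, regarded as a subset of a large flat torus. We obtain an admissible coframe on $\R^n$ which equals $\theta_b$ outside $T$. It equals $dx$ outside the solid cylinder $\{\abs{x'}\leq3,\ \abs{x_n}\leq2\}$.

Carry this out for $b=\eps e_i$, where $i=1,\dots,n$ and $\eps$ is small. For each $j\geq1$, insert into the standard coframe $dx$ a copy of the one with $i\equiv j\pmod n$, scaled by $4^{-j}/100$ and centered at $4^{-j}e_1$. The result is an admissible coframe $\theta$. Let $P$ be the compact set consisting of the origin and the scaled solid cylinders, and let $b_j=4^{-j}\eps e_i/100$.

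Suppose that $d(u\Omega)=0$ in a ball $B$ around the origin. We may take its radius to be $2\cdot4^{-j_0}$ for some $j_0$. Wherever $\theta$ is smooth and closed, $u$ is a holomorphic function of the local primitives of $\theta$. In particular, $u$ is holomorphic in the usual sense on the connected set $B\setminus P$. By Hartogs' theorem, this restriction extends to a holomorphic function $\tilde u$ on $B$.

For $j\geq j_0$, consider the channel through the $j$th cylinder which corresponds to $\{\abs{x'}<1,\ \abs{x_n}<3\}$. There $\theta$ has a smooth primitive $Y$, with values in $B$, which equals $x$ at the lower end and $x+b_j$ at the upper end. We have $u=\tilde u\circ Y$ at the lower end, and hence in the whole channel. At the upper end this gives
\[
 \tilde u(x)=\tilde u(x+b_j).
\]
By the identity theorem, this equation holds on all of $B\cap(B-b_j)$. Letting $j\to\infty$ in each residue class modulo $n$, we see that all partial derivatives of $\tilde u$ vanish. Thus $u$ is constant on $B\setminus P$.
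\end{proof}

\end{document}
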